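\documentclass[oneside,english]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GK}{\Gamma_K}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title{Asymptotics for $G$-Extensions by Discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
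Let $G$ be a transitive permutation group that occurs as a Galois group over a number field $K$, and suppose that each element of minimal index commutes with its conjugates. We prove that the number of $G$-extensions of $K$ with discriminant norm less than $X$ is $X^{a(G)}P(\log X)+O(X^{a(G)-\delta})$, where $a(G)$ is Malle's exponent and $P$ is a nonzero polynomial. If the elements of minimal index merely generate a nilpotent group, we bound the count by $X^{a(G)}$ times a power of $\log X$. In neither result need $G$ be solvable. For general $G$ we use Vojta's height inequality, proofs of which were recently announced; for nilpotent $G$ we do not.
\end{abstract}
\maketitle

\section{Overview}

Malle's conjecture predicts that the number of extensions of a number field with a given Galois group and discriminant norm below $X$ grows like a power of $X$ times a power of $\log X$. Dummit \cite{Dummit} used invariant theory to bound this number by a larger power of $X$. Our aim is to replace that bound by an asymptotic formula with a power-saving error term, for as many groups as we can.

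In Section \ref{sec:background} we review earlier work and state the results. In Section \ref{sec:vojta} we bound the number of fields with given ramification; this yields Malle's exponent up to an $\epsilon$. The main work is in Section \ref{sec:main}, where we remove the $\epsilon$ and obtain the asymptotic formula. Section \ref{sec:example} contains an example, and we end by describing what remains open.

\section{Notation and Background}\label{sec:background}

Let $K$ be a number field with absolute Galois group $\GK$. For a finite place $v$ of $K$ we write $q_v$ for its norm, and we fix an inertia group $I_v$ and a Frobenius element $\Fr_v$ in $\GK$. We write $D_L$ for the absolute value of the discriminant of a number field $L$. All homomorphisms and cocycles are continuous.

Throughout, $G\leq S_n$ is transitive, $n\geq2$, and $g=|G|$. Implied constants may depend on $K$, $G$, $\epsilon$ and other parameters that have been fixed.

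\subsection{Counting Extensions of Fixed Degree}

Let $N_{K,n}(X)$ be the number of extensions $L/K$ of degree $n$, up to $K$-isomorphism, whose relative discriminant has norm less than $X$. It is expected to be asymptotic to a multiple of $X$, and this is known for $n\leq5$ (see \cite{BSW} and its references). Schmidt \cite{Schmidt} proved $N_{K,n}(X)\ll X^{(n+2)/4}$. The exponent was lowered to $\exp(O(\sqrt{\log n}))$ by Ellenberg and Venkatesh \cite{EV}, and, for $K=\Q$, to $O(\log^3n)$ by Couveignes \cite{Couveignes} and to $O(\log^2n)$ by Lemke Oliver and Thorne \cite{LOT}.

\subsection{Counting Extensions with Specified Galois Closure}

Let $N_{K,n}(X;G)$ count those extensions for which the Galois action on the $n$ embeddings is permutation-isomorphic to $G$. These are the \emph{$G$-extensions}.

\begin{thm*}[Dummit]
Let $G\neq S_n$, let $f_1,\dots,f_n$ be primary invariants of $G$ of minimal degrees in nondecreasing order, and let $t$ bound the degrees over $K$ of the proper subextensions of a $G$-extension. Then
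\[
N_{K,n}(X;G)\ll X^{\frac{1}{2(n-t)}\left[\sum_{i=2}^{n}\deg f_i-\frac{1}{[K:\Q]}\right]+\epsilon}.
\]
\end{thm*}

Lemke Oliver improved this for large groups. He obtained the exponent $O(\log n)$ for primitive groups other than $A_n$ and $S_n$ \cite{LO1}, and $4/\sqrt{n}$ for regular groups \cite{LO2}.

To state the expected answer, let $\ind(y)$ be $n$ minus the number of orbits of $y\in G$.

\begin{defn}
Put $\nu=\min_{y\neq1}\ind(y)$ and $a(G)=1/\nu$. Let $\MM$ be the set of elements of index $\nu$, and let $T$ be the normal subgroup that they generate.

For $C\subseteq G$ stable under invertible powers, let $C(-1)$ be the set of homomorphisms $\ft:\mu_g\to G$ whose image is generated by an element of $C$. A homomorphism $\rho:\GK\to G$ makes $\GK$ act on $\MM(-1)$ by
\[
(\gamma\ft)(\zeta)=\rho(\gamma)\,\ft(\gamma^{-1}\zeta)\,\rho(\gamma)^{-1}.
\]
Let $b^*(K,G)$ be the largest number of orbits of this action as $\rho$ ranges over surjections.
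\end{defn}

Malle \cite{Malle} conjectured that $N_{K,n}(X;G)\sim cX^{a(G)}(\log X)^{b-1}$. His value of $b$ is the number of orbits when the field cut out by $\rho$ is linearly disjoint from $K(\mu_g)$. Kl\"uners \cite{K1} showed that other $\rho$ can dominate, which is why we take a maximum, as in \cite{ALOWW}.

An asymptotic formula of this shape was proved by Wright \cite{Wright} for abelian $G$. Koymans and Pagano \cite{KP} proved it for regular nilpotent $G$ with $T$ central. Alberts, Lemke Oliver, Wang and Wood \cite{ALOWW} proved it for $T$ abelian under a hypothesis on the number of $G/T$-extensions and on class group torsion, which they verified for nilpotent $G$ and in many other cases. Alberts and Bucur \cite{AB} brought multiple Dirichlet series to the problem. Their method applies when $\MM$ lies in a union of abelian normal subgroups, but in that generality it is conditional on subconvexity bounds such as the Lindel\"of hypothesis. For nilpotent $G$, Kl\"uners \cite{K2} proved an upper bound $X^{a(G)}(\log X)^{O(1)}$.

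\subsection{Outline of Results}

In Section \ref{sec:main} we prove the following.

\begin{thm}\label{thm:main}
Let $K$ be a number field and $G\leq S_n$ a transitive group such that $K$ has at least one $G$-extension.
\begin{enumerate}
\item If $T$ is nilpotent, then $N_{K,n}(X;G)\ll X^{a(G)}(\log X)^{|\MM|-1}$.
\item If every element of $\MM$ commutes with all of its conjugates in $G$, then there are $\delta>0$ and a nonzero polynomial $P$ of degree at most $b^*(K,G)-1$ such that
\[
N_{K,n}(X;G)=X^{a(G)}P(\log X)+O(X^{a(G)-\delta}).
\]
\item If $T$ is abelian, then $P$ has degree exactly $b^*(K,G)-1$.
\end{enumerate}
\end{thm}

Nothing is assumed about $G/T$. The proof uses Vojta's height inequality, stated as Theorem \ref{thm:vojta} below. Proofs of it were announced in December 2026 by Alp\"oge and a collaborator \cite{Alpoge} and by OpenAI \cite[Theorem A]{OAI}. These have not yet appeared in a journal and we have not checked them; we use only the statement. When $G$ is nilpotent, Theorem \ref{thm:main} does not depend on Vojta's inequality (Remark \ref{rem:nilpotent}). In particular, part (2) holds without it for every transitive group of nilpotency class two, over every number field.

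The proof of (2) has four steps.
\begin{enumerate}
\item Bound the number of extensions with a given set of ramified primes.
\item Give each class in $\MM$ its own complex variable, and continue the generating series in one variable at a time by Poisson summation, following \cite{FLN,AO}.
\item Control the resulting $L$-functions by a zero-density estimate. This takes the place of the Lindel\"of hypothesis.
\item Combine the continuations by Bochner's tube theorem, as Alberts and Bucur do.
\end{enumerate}
The idea of summing over $G/T$-extensions is that of \cite{ALOWW}.

\section{Fields with Given Ramification}\label{sec:vojta}

For a place $w$ of a number field $F$ above $p\leq\infty$, let $|\cdot|_w$ extend $|\cdot|_p$, and put $n_w=[F_w:\Q_p]/[F:\Q]$. Heights are absolute and logarithmic. For an algebraic point $P$ with field of definition $F$, and a divisor $E$ with Weil functions $\lambda_{E,w}$, put
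\[
d(P)=\frac{\log D_F}{[F:\Q]},\qquad
N^{(1)}(E,P)=\sum_{w\nmid\infty}n_w\min\{\lambda_{E,w}(P),-\log|\varpi_w|_w\},
\]
where $\varpi_w$ is a uniformizer. The following is the ample case of \cite[Conjecture 2.3]{Vojta}.

\begin{thm}[Vojta's inequality \cite{Alpoge,OAI}]\label{thm:vojta}
Let $\bar Y$ be a smooth projective variety over a number field, $E$ a reduced simple normal crossings divisor, and $\mathcal{A}$ an ample divisor. Given $e\geq1$ and $\epsilon>0$, there is a proper closed subset of $\bar Y$ outside which every point $P$ of degree at most $e$ satisfies
\[
h_{K_{\bar Y}+E}(P)\leq N^{(1)}(E,P)+d(P)+\epsilon h_{\mathcal A}(P)+O(1).
\]
\end{thm}

We use it to show that algebraic integers from different fields repel one another. McKinnon \cite{McKinnon} used Vojta's conjecture in a similar way to count points on K3 surfaces. For an application of the same recent work to counting polynomials, see \cite{BP}.

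First we restate the inequality in terms of tangent spaces. Let $\PP\subset\bar\Q[y_1,\dots,y_r]$ be a finite set containing the coordinates. Let $F$ be a number field containing the coefficients of $\PP$, let $P\in\OO_F^r$, and let $R$ be a positive squarefree integer. Define
\[
U_w=\begin{cases}
\{v\in\bar F_w^{\,r}:|df_P(v)|_w\leq|f(P)|_w\text{ for all }f\in\PP\}&\text{if }w\mid R\infty,\\
\{v\in\bar F_w^{\,r}:|v_i|_w\leq1\text{ for all }i\}&\text{otherwise.}
\end{cases}
\]
For linear forms $\xi=(\xi_1,\dots,\xi_u)$ on $F^r$, let $\|\xi\|_w$ be the supremum of $|\det(\xi_i(v_j))|_w$ over $v_1,\dots,v_u\in U_w$.

\begin{lem}\label{lem:tangent}
Given $\PP$ and $e$, one can cover $\mathbb{A}^r_{\bar\Q}$ by finitely many smooth irreducible locally closed subvarieties $Y$ with the following property. Suppose that $[F:\Q]\leq e$, that $F$ is unramified at the primes not dividing $R$, and that all conjugates of the coordinates of $P$ have absolute value at most $B\geq1$. If $P\in Y$ and $\xi$ restricts to a basis of the dual of $T_PY$, then
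\[
\prod_w\|\xi\|_w^{n_w}\gg_{\PP,e}R^{-2}B^{-1}.
\]
\end{lem}

\begin{proof}
By Noetherian induction it suffices to find a suitable dense open subset $Y$ of a given irreducible closed subvariety. The case of a point is trivial. Otherwise choose a smooth dense open subset $Y_0$ on which every $f\in\PP$ is zero or a unit. Choose a smooth projective compactification $\bar Y$ such that $E=\bar Y\setminus Y_0$ is a simple normal crossings divisor and each $y_i$ extends to a morphism $\bar Y\to\mathbb{P}^1$. These data are defined over a fixed number field. Adjoining it to $F$ does not change the product to be bounded.

Give $T_{\bar Y}$ and $T_{\bar Y}(-\log E)$ adelic norms, coming from a smooth model at almost all places. There are constants $C_w$, depending only on the rational place below $w$ and almost all equal to $1$, with two properties.
\begin{itemize}
\item If $w\mid R\infty$, the unit ball of $T_{\bar Y}(-\log E)_P$ lies in $C_wU_w$. This holds because $df/f$ is a global section of $\Omega^1_{\bar Y}(\log E)$ for each $f\in\PP$ that is a unit on $Y_0$, while $df$ vanishes on $T_PY_0$ for the others.
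\item If $w\nmid R\infty$, the unit ball of $T_{\bar Y,P}$ lies in $C_wU_w$. This holds because $y_i$ is a morphism to $\mathbb{P}^1$ and $|y_i(P)|_w\leq1$.
\end{itemize}
Let $\omega\neq0$ be the restriction of $\xi_1\wedge\dots\wedge\xi_u$ to $T_P\bar Y$. Its norm in $K_{\bar Y}+E$ is $\exp(-\lambda_{E,w}(P))$ times its norm in $K_{\bar Y}$. Computing the height with $\omega$ therefore gives
\[
h_{K_{\bar Y}+E}(P)\geq-\sum_wn_w\log\|\xi\|_w+\sum_{w\nmid R\infty}n_w\lambda_{E,w}(P)-O(1).
\]
On the other hand,
\[
N^{(1)}(E,P)\leq\log R+\sum_{w\nmid R\infty}n_w\lambda_{E,w}(P)+O(1),\qquad d(P)\leq\log R+O(1),
\]
and $h_{\mathcal A}(P)\ll\log B+1$ on $Y_0$. Apply Theorem \ref{thm:vojta} with $\epsilon$ small, and let $Y$ be the complement in $Y_0$ of the exceptional set.
\end{proof}

\begin{prop}\label{prop:mult}
Fix $m\geq2$. The number of number fields of degree $m$ unramified at the primes not dividing a squarefree integer $N$ is $\ll N^\epsilon$.
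\end{prop}

\begin{proof}
We may assume that $N$ is large and divisible by all primes up to $m$. The fields $L$ in question have $D_L\ll N^{m-1}$. At the cost of a factor $O(\log N)$, we consider only the set $\mathcal L$ of isomorphism classes with $D\leq D_L<2D$, for some $D\geq 1$. Fix $0<\delta<1$ and put
\[
t=N^\delta,\qquad H=N^m,\qquad Q=t^{m+1}H^mD^{-1/2},
\]
so that $H\leq Q\leq N^{m^2+m+1}$. We will show that $|\mathcal L|\ll t^{m+1}$.

Order the embeddings of each $L$, so that $L\subset\bar\Q^m$, and let $|x|$ be the largest absolute value of a conjugate of $x$. The successive minima of $\OO_L$ are at least $1$ and have product $\asymp D^{1/2}$, so they are all $o(H)$. Hence $\OO_L$ contains $\asymp Q/t^{m+1}$ generators $x$ of $L$ with $|x|\leq H$, and $\ll Q/t$ elements $v$ with $|v|\leq tH$.

\emph{Step 1: the pigeonhole principle.} For such $x$ and $v\neq0$, the polynomial
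\[
\phi_{x,v}(c)=\sum_{i=1}^mv_i\prod_{i'\neq i}(c-x_{i'})\in\Z[c]
\]
is nonzero and has coefficients of size $N^{O(1)}$. It therefore vanishes identically modulo only $O(1)$ primes $q\in[Q,2Q]$. So among the $\gg Q^2/\log Q$ pairs $(q,c)$ with $q$ such a prime and $0\leq c<q$, only $O(Q)$ have $q\mid\phi_{x,v}(c)$. Summing over $v$, we see that for each $x$, all but a proportion $O(\log Q/t)$ of the pairs have the following property:
\begin{equation}\label{eq:good}
\Lambda_x=\{v\in\OO_L:q\mid\phi_{x,v}(c)\}\text{ contains no }v\neq0\text{ with }|v|\leq tH.
\end{equation}
Fix a pair $(q,c)$ for which \eqref{eq:good} holds for at least half of all $(L,x)$. There are then an integer $0\leq b<q$ and a set $\Sigma\subset\bar\Q^m$ of $\gg|\mathcal L|/t^{m+1}$ vectors $x$ that satisfy \eqref{eq:good} and $\prod_i(c-x_i)\equiv b\pmod q$. It remains to prove $|\Sigma|\ll1$.

\emph{Step 2: the linear forms.} Fix $k$ with $(k-2)\delta>13m^2$. Use coordinates $y_{ji}$ (for $j\leq k$ and $i\leq m$), $y'$ and $y''$ on $\mathbb{A}^{km+2}$. Let $\PP$ consist of $y'$, $y''$, the polynomials
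\[
f_j=\prod_i(y''-y_{ji})-y',
\]
and all linear forms in one block $(y_{j1},\dots,y_{jm})$ with coefficients in $\mu_{m!}\cup\{0\}$.

Take any $x^{(1)},\dots,x^{(k)}\in\Sigma$, lying in fields $L_1,\dots,L_k$. Apply Lemma \ref{lem:tangent} to $P=(x^{(1)},\dots,x^{(k)},b,c)$, with $F=\Q(\mu_{m!},P)$, $R=\operatorname{lcm}(N,q)$ and $B=2Q$. Let $Y$ be a member of the cover containing $P$, and put $u=\dim Y$.

By \eqref{eq:good} and the transference theorem, $\Hom(\Lambda_{x^{(j)}},\Z)$ contains $m$ independent elements of norm $\ll1/(tH)$. We view them as linear forms in the $j$th block, with coefficients in $F$. Together with $dy'$ and $dy''$, these $km$ forms are a basis of the dual of $F^{km+2}$. Choose from this basis $u$ forms $\xi$ that are independent on $T_PY$. At least $u-2$ of them are block forms, so
\[
\|\xi\|_w\ll t^{2-u}Q^2\qquad(w\mid\infty).
\]

\emph{Step 3: the finite places.} Let $w\mid p$, and let $M_j\subset\bar F_w^{\,m}$ be the span of $\OO_{L_j}$ over the valuation ring of $\bar F_w$. We claim that for $p>m$ the $j$th block of any $v\in U_w$ lies in $M_j$.

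If $p\nmid N$, then $M_j$ contains all integral vectors and the claim is clear. If $p\mid N$, then $\OO_{L_j}\otimes\Z_p^{\mathrm{ur}}$ is a product of rings $\Z_p^{\mathrm{ur}}[p^{1/e}]$. So $M_j$ has a basis of vectors $p^{h/e}(\zeta^h)_{\zeta\in\mu_e}$ with $0\leq h<e$, each supported on the $e$ coordinates belonging to one factor. The coordinate functions for this basis are scalar multiples of linear forms $\ell\in\PP$. Since $x^{(j)}\in M_j$ and $|\ell(v)|_w\leq|\ell(P)|_w$, the claim follows. For $p\leq m$ it holds up to a bounded power of $p$, because $\operatorname{ord}_pD_{L_j}$ is bounded.

Now $\Hom(\Lambda_{x^{(j)}},\Z)=\Hom(\OO_{L_j},\Z)+\Z\phi_j/q$, where $\phi_j(v)=\phi_{x^{(j)},v}(c)$. Thus $\|\xi\|_w\ll1$ for $p\leq m$, and $\|\xi\|_w\leq1$ for all other $p\neq q$. For $p=q$, observe that $q\mid f_j(P)$ and that $\phi_j+(df_j)_P$ is an integer combination of $dy'$ and $dy''$. Each $\xi_i$ is therefore a form bounded by $1$ on $U_w$ plus $q^{-1}$ times an integer combination of $dy'$ and $dy''$. Expanding the wedge product gives $\|\xi\|_w\leq q^2$.

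\emph{Step 4: conclusion.} Lemma \ref{lem:tangent} now gives $t^{u-2}\ll N^2Q^7\leq N^{13m^2}$, so $u<k$ when $N$ is large. Hence $\Sigma^k\times\{(b,c)\}$ lies in a fixed variety of dimension less than $k$. For each $i$, the projection of this variety to the coordinates $(y_{1i},\dots,y_{ki})$ lies in a fixed hypersurface of $\mathbb{A}^k$. A hypersurface contains the $k$th Cartesian power of a set only if the size of that set is at most its degree. So each coordinate takes boundedly many values on $\Sigma$, and $|\Sigma|\ll1$.
\end{proof}

\begin{cor}\label{cor:mult}
Let $S$ be a finite set of places of $K$ containing the infinite ones, and let $R_S$ be the product of the norms of its finite places.
\begin{enumerate}
\item There are $\ll R_S^\epsilon$ homomorphisms from $\GK$ to a fixed finite group that are unramified outside $S$.
\item If $A$ is a $\GK$-module of bounded order, unramified outside $S$, then there are $\ll R_S^\epsilon$ cocycles $\GK\to A$ that vanish on $I_v$ for all $v\notin S$.
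\item For every transitive $G$ we have $N_{K,n}(X;G)\ll X^{a(G)+\epsilon}$.
\end{enumerate}
\end{cor}

\begin{proof}
A homomorphism as in (1) cuts out a field of bounded degree, unramified at the primes not dividing $D_KR_S$, and each field arises boundedly often. A cocycle as in (2) defines a homomorphism to $A\rtimes\operatorname{Aut}(A)$. For (3), each tamely ramified prime divides the discriminant at least $\nu$ times, so there are $O(X^{a(G)})$ possible sets of ramified primes.
\end{proof}

\section{Proof of Main Counting Theorem}\label{sec:main}

For $\rho:\GK\to G$, let $c_v(\rho)$ be the Artin conductor exponent at $v$ of the associated permutation representation, and put $\operatorname{disc}\rho=\prod_vq_v^{c_v(\rho)}$. If $v\nmid g$, then $c_v(\rho)$ is the index of a generator of $\rho(I_v)$. The number of surjections with $\operatorname{disc}\rho<X$ is $[N_{S_n}(G):C_{S_n}(G)]\cdot N_{K,n}(X;G)$, so we may count surjections.

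For $\pi:\GK\to G/T$, let $R_\pi$ be the product of $q_v$ over the finite places $v\nmid g$ at which $\pi$ ramifies. At these places every lift $\rho$ of $\pi$ has $c_v(\rho)\geq\nu+1$. By Corollary \ref{cor:mult},
\begin{equation}\label{eq:pisum}
\sum_\pi R_\pi^{-\sigma}<\infty\qquad\text{for all }\sigma>1.
\end{equation}

We begin with part (1), which adapts the central series argument of \cite{K2}.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Fix $\pi$, and let $S$ consist of the places dividing $g\infty$ or ramified in $\pi$. For $v\notin S$ fix a generator $\tau_v$ of tame inertia. A lift $\rho$ of $\pi$ determines elements $y_v=\rho(\tau_v)\in T$, and
\[
\operatorname{disc}\rho\geq R_\pi^{\nu+1}\prod_{v\notin S}q_v^{\ind(y_v)}.
\]
Let $(T_i)$ be the lower central series of $T$. Two lifts with the same $y_v$ that agree modulo $T_i$ differ modulo $T_{i+1}$ by a cocycle with values in $T_i/T_{i+1}$. The action on this module is through $\pi$, and the cocycle vanishes on $I_v$ for $v\notin S$. By Corollary \ref{cor:mult}, each family $(y_v)$ therefore comes from $\ll R_\pi^\epsilon$ lifts.

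The series $\prod_v\sum_{y\in T}q_v^{-s\ind(y)}$ is $\zeta_K(\nu s)^{|\MM|}$ times a Dirichlet series that converges absolutely for $\Re s>1/(\nu+1)$. So the number of families $(y_v)$ arising from lifts with $\operatorname{disc}\rho<X$ is
\[
\ll(X/R_\pi^{\nu+1})^{1/\nu}(\log X)^{|\MM|-1}.
\]
Now sum over $\pi$ using \eqref{eq:pisum}.
\end{proof}

For part (2) we need three lemmas. The first is Poisson summation. Let $A$ be a finite $\GK$-module killed by $g$, and put $A^*=\Hom(A,\mu_g)$ and $A(-1)=\Hom(\mu_g,A)$. For $y\in A^*$ and $\ft\in A(-1)$ we have $y\circ\ft\in\Z/g\Z$, and we put $\langle y,\ft\rangle=\exp(2\pi i(y\circ\ft)/g)$. This pairing is Galois invariant.

Let $S$ be a finite set containing the places that divide $g\infty$ or ramify in $A$. For $v\notin S$, the tame character $I_v\to\mu_g$ identifies the restriction to $I_v$ of a local cohomology class with an element of $A(-1)$. For a function $W_v$ on $H^1(K_v,A)$, put
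\[
\widehat W_v(x)=\frac{1}{|H^0(K_v,A)|}\sum_{f\in H^1(K_v,A)}W_v(f)\exp(2\pi i\operatorname{inv}_v(f\cup x)).
\]

\begin{lem}\label{lem:poisson}
Let $W_v$ be arbitrary for $v\in S$. For $v\notin S$ suppose that $W_v(f)=w_v((f+f_v)|_{I_v})$, where the classes $f_v\in H^1(K_v,A)$ are almost all zero, and the $w_v$ are even functions on $A(-1)$ with $w_v(0)=1$ and $\sum_v\sum_{\ft\neq0}|w_v(\ft)|<\infty$. Then
\[
\sum_{f\in Z^1(\GK,A)}\prod_vW_v(f)=\frac{|A|}{|H^0(K,A^*)|}\sum_x\theta_x\prod_{v\in S}\widehat W_v(x)\prod_{v\notin S}\ \sum_{\ft\in A(-1)^{\Fr_v}}\langle x(\Fr_v),\ft\rangle w_v(\ft).
\]
Here $x$ runs over the classes in $H^1(K,A^*)$ unramified outside $S$. The factor $\theta_x$ is a root of unity depending only on $x$ and the $f_v$, and it is $1$ if all $f_v$ vanish.
\end{lem}

\begin{proof}
Suppose first that almost all $w_v$ are supported at $0$. By Poitou--Tate duality and the Greenberg--Wiles formula (see \cite{AO}),
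\[
\frac{1}{|H^0(K,A)|}\sum_{f\in H^1(K,A)}\prod_vW_v(f)=\frac{1}{|H^0(K,A^*)|}\sum_{x\in H^1(K,A^*)}\prod_v\widehat W_v(x).
\]
Each class on the left contains $|A|/|H^0(K,A)|$ cocycles.

Let $v\notin S$. The unramified subgroup of $H^1(K_v,A)$ has order $|H^0(K_v,A)|$ and quotient $A(-1)^{\Fr_v}$, and its annihilator is the unramified subgroup of $H^1(K_v,A^*)$. So $\widehat W_v(x)=0$ unless $x$ is unramified at $v$. In that case the local pairing is $\langle x(\Fr_v),f|_{I_v}\rangle^{\pm1}$, and the sign is immaterial since $w_v$ is even. Translation by $f_v$ multiplies $\widehat W_v(x)$ by a root of unity. This proves the formula. The general case follows by passing to the limit, since the sum over $x$ is finite.
\end{proof}

We call a complex representation \emph{monomial} if it is a direct sum of lines that are permuted by the group. Given a cocycle $x$ as above and a Galois-stable subset $\mathcal C\subseteq A(-1)$, define a monomial representation $V_x$ with basis $(e_\ft)_{\ft\in\mathcal C}$ by
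\[
\gamma e_\ft=\langle x(\gamma),\gamma\ft\rangle\,e_{\gamma\ft}.
\]
The cocycle identity says that this is an action. For $v\notin S$,
\begin{equation}\label{eq:trace}
\tr V_x(\Fr_v)=\sum_{\ft\in\mathcal C^{\Fr_v}}\langle x(\Fr_v),\ft\rangle.
\end{equation}
The trivial representation occurs in $V_x$ at most once for each orbit in $\mathcal C$. It occurs once for every orbit only if $V_x\cong V_0$.

If $V$ is a monomial representation of $\operatorname{Gal}(E/K)$, then $L(z,V)$ is a product of Hecke $L$-functions. Its only possible pole is at $z=1$, of order the multiplicity $r(V)$ of the trivial representation. If $[E:K]$ and $\dim V$ are bounded, the convexity bound \cite[Chapter 5]{IK} gives a constant $c$ such that, for each fixed $0<\eta\leq1/4$,
\begin{equation}\label{eq:convexity}
(z-1)^{r(V)}L(z,V)\ll D_E^{c\eta}(1+|z|)^c\qquad(1-\eta\leq\Re z\leq2).
\end{equation}
This is too weak for our purposes. To improve it for most $E$, we first factor $L(z,V)$ into Hecke $L$-functions that are orthogonal to those of other fields.

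\begin{lem}\label{lem:pure}
Let $N$ be a nilpotent normal subgroup of a finite group $\mathcal G$. Every monomial representation of $\mathcal G$ is a direct sum of monomial representations $U$ such that all irreducible constituents of $U$ have the same kernel in $N$.
\end{lem}

\begin{proof}
We use induction on $|N|$, the case $N=1$ being trivial. Let $Z$ be the centre of $N$. The span of a $Z$-orbit of lines is induced from a character of a subgroup of the abelian group $Z$. It is therefore multiplicity-free, and splits canonically into $Z$-eigenlines. The group $\mathcal G$ permutes these spans, so it permutes the eigenlines.

Collect the eigenlines according to the $\mathcal G$-orbit of their character. Each resulting summand is monomial, and all of its constituents contain the same characters of $Z$, so they have the same kernel $Z_0$ in $Z$. If $Z_0=1$, they are all faithful on $N$, because a nontrivial normal subgroup of $N$ meets $Z$ nontrivially. Otherwise apply the induction hypothesis to $\mathcal G/Z_0$.
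\end{proof}

The next lemma uses the Hal\'asz--Montgomery method \cite{Montgomery}. For related zero-density estimates in families of fields, see \cite{LOTZ}.

\begin{lem}\label{lem:density}
Fix $m$. There is a constant $c=c(K,m)$ with the following property. For each $0<\eta\leq1/32$ and each Galois extension $F/K$ of degree at most $m$, there is a set $\mathcal B_F$ of extensions of $F$ such that:
\begin{enumerate}
\item The number of $B\in\mathcal B_F$ with $D_B\leq Q$ is $\ll Q^{c\eta}$.
\item Let $E\supseteq F$ be Galois of degree at most $m$ over $K$, with $\operatorname{Gal}(E/F)$ nilpotent. Then $E$ has a subfield $B\in\mathcal B_F$ such that every monomial representation $V$ of $\operatorname{Gal}(E/K)$ with $\dim V\leq m$ satisfies
\[
(z-1)^{r(V)}L(z,V)\ll D_E^\epsilon D_B^{c\eta}(1+|z|)^c\qquad(1-\eta\leq\Re z\leq2).
\]
\end{enumerate}
The implied constants do not depend on $F$ or $E$.
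\end{lem}

\begin{proof}
Let $E'\supseteq F$ be Galois of degree at most $m$ over $K$. Say that a monomial representation $U$ of $\GK$, of dimension at most $m$, \emph{belongs to} $E'$ if every irreducible constituent has kernel $\operatorname{Gal}(\bar K/E')$ in $\operatorname{Gal}(\bar K/F)$. If $E'\neq F$, then $L(z,U)$ is entire. If $U$ and $U'$ belong to different fields, they have no common constituent, and since $U\otimes\overline{U'}$ is monomial, $L(z,U\otimes\overline{U'})$ is entire.

Call $E'\neq F$ \emph{bad} if $L(z,U)$ has a zero with $\Re z\geq1-2\eta$ and $|\Im z|\leq2D_{E'}$, for some $U$ belonging to $E'$. Let $\mathcal B_F$ consist of $F$ and the bad fields.

To prove (2), let $B$ be a subfield of $E$ in $\mathcal B_F$ of largest discriminant. By Lemma \ref{lem:pure}, $V$ is a sum of at most $m$ representations $U$, each belonging to some $E'\subseteq E$. If $E'\in\mathcal B_F$, or if $|\Im z|>D_{E'}$, we use \eqref{eq:convexity} for $E'$. In the remaining case $L(\cdot,U)$ has no zero in the disc of radius $1+2\eta$ about $2+i\Im z$. The Borel--Carath\'eodory and three circles theorems then give $\log L(z,U)\ll(\log D_{E'})^\vartheta$ for some $\vartheta=\vartheta(\eta)<1$, so $L(z,U)\ll D_E^\epsilon$. Multiplying these bounds proves (2).

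To prove (1), suppose that there are $J$ bad fields of discriminant at most $Q$, with $Q$ large. For each of them choose one representation $U$ and one zero $z_U$ as above. Let $\lambda_U$ be the completely multiplicative function on ideals of $\OO_K$ whose value at $v$ is $\tr U(\Fr_v)$ if $U$ is unramified at $v$ and $q_v>m^{1/\eta}$, and is $0$ otherwise. Then $|\lambda_U(\nn)|\leq N\nn^\eta$. For $U\neq U'$, compare the Euler products of
\[
\mathcal D_U(z)=\sum_\nn\frac{\lambda_U(\nn)}{N\nn^{z}}\qquad\text{and}\qquad\mathcal D_{U,U'}(z)=\sum_\nn\frac{\lambda_U(\nn)\overline{\lambda_{U'}(\nn)}}{N\nn^{z}}
\]
with those of $L(z,U)$ and $L(z,U\otimes\overline{U'})$. This shows that both are holomorphic and $\ll(Q(1+|\Im z|))^{c_1}$ for $\Re z\geq3/4$, with $c_1=c_1(K,m)\geq1$, and that $\mathcal D_U(z_U)=0$.

Put $Y=Q^{32c_1}$ and
\[
M_U(z)=\sum_{N\mathfrak d\leq Y}\frac{\mu(\mathfrak d)\lambda_U(\mathfrak d)}{N\mathfrak d^{z}},\qquad\beta(\nn)=\sum_{\mathfrak d\mid\nn,\ N\mathfrak d\leq Y}\mu(\mathfrak d).
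\]
Then
\[
\sum_\nn\frac{\beta(\nn)\lambda_U(\nn)}{N\nn^{z_U}}e^{-N\nn/Y^4}=\frac1{2\pi i}\int_{(2)}\mathcal D_U(z_U+w)M_U(z_U+w)Y^{4w}\Gamma(w)\,dw.
\]
The integrand has no pole at $w=0$. Moving to the line $\Re(z_U+w)=3/4$ bounds the integral by $O(Q^{2c_1}Y^{-3/4+9\eta})=o(1)$. On the left, the term $\nn=(1)$ is $1+o(1)$, the terms with $1<N\nn\leq Y$ vanish, and those with $N\nn>Y^5$ contribute $o(1)$. So the terms with $Y<N\nn\leq Y^5$ have a sum of absolute value at least $1/2$.

Add these sums over $U$, with unimodular coefficients making each one positive, and apply Cauchy's inequality in $\nn$. The weight $e^{-N\nn/Y^5}-e^{-N\nn/Y}$ is nonnegative, and is $\gg1$ on our range. Since $\sum_{N\nn\leq Y^5}\beta(\nn)^2/N\nn\ll\log^4Y$, we get
\[
J^2\ll\log^4Y\sum_{U,U'}\Big|\sum_\nn\frac{\lambda_U(\nn)\overline{\lambda_{U'}(\nn)}}{N\nn^{z_U+\bar z_{U'}-1}}\big(e^{-N\nn/Y^5}-e^{-N\nn/Y}\big)\Big|.
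\]
Each diagonal term is trivially $\ll Y^{30\eta}$. For $U\neq U'$ the inner sum is
\[
\frac1{2\pi i}\int_{(2)}\mathcal D_{U,U'}(z_U+\bar z_{U'}-1+w)(Y^{5w}-Y^w)\Gamma(w)\,dw.
\]
Move the contour until the argument of $\mathcal D_{U,U'}$ has real part $3/4$. No pole is crossed, and there $-1/4\leq\Re w\leq-1/8$. The integral is thus $\ll Q^{2c_1}Y^{-1/8}=Y^{-1/16}$. Hence $J^2\ll(JY^{30\eta}+J^2Y^{-1/16})\log^4Y$, and so $J\ll Y^{31\eta}$.
\end{proof}

We can now prove the rest of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}(2) and (3)]
Let $C_1,\dots,C_k$ be the classes of $\MM$ under conjugation and invertible powers. By hypothesis each $A_j=\langle C_j\rangle$ is an abelian normal subgroup of $G$. By Fitting's theorem $T=A_1\cdots A_k$ is nilpotent.

\emph{Step 1: a series in several variables.} Let $\chi:\GK\to(\Z/g\Z)^\times$ be the cyclotomic character. Sort the surjections $\rho$ by the image $H$ of $(\rho,\chi)$, and fix one $H$ that occurs. The number $b_j$ of Galois orbits on $C_j(-1)$ depends only on $H$, and $\sum_jb_j\leq b^*(K,G)$.

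For $\mathbf z=(z_0,\dots,z_k)$ and any homomorphism $\rho$, put $W_v(\rho)=1$ for infinite $v$, and for finite $v$ put
\[
W_v(\rho)=\begin{cases}q_v^{-z_j}&\text{if $v\nmid g$ and $\rho(I_v)$ is generated by an element of }C_j,\\
q_v^{-z_0c_v(\rho)/\nu}&\text{otherwise.}\end{cases}
\]
Let $Z(\mathbf z)=\sum_\rho\prod_vW_v(\rho)$, summed over those $\rho$ for which $(\rho,\chi)$ has image $H$. Thus $Z(\nu s,\dots,\nu s)=\sum_\rho(\operatorname{disc}\rho)^{-s}$.

Let $0<\eta\leq\min\{1/32,1/(2\nu+2)\}$ be small, so that
\begin{equation}\label{eq:slack}
(1-\eta)\frac{\nu+1}{\nu}\geq1+\frac1{2\nu}.
\end{equation}
By Corollary \ref{cor:mult}, $Z$ converges absolutely when $\Re z_0>1-\eta$ and $\Re z_j>1$ for all $j\geq1$. Put $\kappa=\eta/(2k)$, and for $1\leq j\leq k$ let
\[
\Omega_j=\{\mathbf z:\ 1-\eta<\Re z_0,\Re z_j<2,\quad1+\kappa<\Re z_{j'}<2\text{ for }j'\neq0,j\}.
\]
We claim that $(z_j-1)^{b_j}Z$ extends holomorphically to $\Omega_j$ and is $\ll(1+|z_j|)^{O(1)}$ there.

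\emph{Step 2: Poisson summation in $A_j$.} Group the terms of $Z$ according to $\psi=\rho\bmod A_j$. Put $\pi=\psi\bmod T$, and let $S$ consist of the places dividing $g\infty$ or ramified in $\psi$. Let $\mathfrak r$ be the product of the primes $v\nmid g$ that ramify in $\psi$ but not in $\pi$.

By M\"obius inversion on the subgroups $H'\leq H$, the contribution of $\psi$ is a fixed linear combination of sums over all lifts $\rho$ of $\psi$ with $(\rho,\chi)(\GK)\subseteq H'$. If there is one such lift $\rho_0$, then these lifts are exactly the $f\rho_0$ with $f\in Z^1(\GK,A)$, where
\[
A=\{y\in A_j:(y,1)\in H'\}
\]
and $\GK$ acts on $A$ through $\psi$. The weight $W_v(f\rho_0)$ depends only on the class of $f$ in $H^1(K_v,A)$. For $v\notin S$ we can write $\rho_0=f_vu_v$ locally, where $u_v$ is the unramified homomorphism with $u_v(\Fr_v)=\rho_0(\Fr_v)$ and $f_v$ is a cocycle with values in $A$. So Lemma \ref{lem:poisson} applies in the region of absolute convergence.

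Form $V_x$ from the set $\mathcal C=(C_j\cap A)(-1)$, so that $r(V_x)\leq b_j$. On $\Omega_j$ the local factors in Lemma \ref{lem:poisson} behave as follows.
\begin{itemize}
\item For $v\notin S$, the factor is $1+\tr V_x(\Fr_v)q_v^{-z_j}+O(q_v^{-1-\kappa})$, by \eqref{eq:trace} and \eqref{eq:slack}.
\item For $v\mid\mathfrak r$, the inertia generator of any local lift lies outside $A_j$, so $\widehat W_v\ll q_v^{-1-\kappa}$.
\item For finite $v\nmid g$ ramified in $\pi$, it lies outside $T$, so $\widehat W_v\ll q_v^{-1-1/(2\nu)}$.
\item For $v\mid g\infty$, we have $\widehat W_v\ll1$.
\end{itemize}
A constant raised to the power $|S|$ is $\ll(R_\pi N\mathfrak r)^\epsilon$. So the term indexed by $(\psi,H',x)$ equals $L(z_j,V_x)$ times a function that is holomorphic on $\Omega_j$ and
\begin{equation}\label{eq:term}
\ll R_\pi^{-1-1/(2\nu)+\epsilon}N\mathfrak r^{-1-\kappa+\epsilon}.
\end{equation}
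By Corollary \ref{cor:mult}, there are $\ll(R_\pi N\mathfrak r)^\epsilon$ triples $(\psi,H',x)$ with given $\pi$ and $\mathfrak r$.

\emph{Step 3: summing the terms.} Let $F$ be the field cut out by $\pi$ and $\chi$. Let $E$ be the field cut out by $\psi$, $\chi$ and a cocycle representing $x$. The extension $E/K$ is Galois and unramified outside $S$, and $V_x$ factors through its Galois group. Both $[E:K]$ and $\dim V_x$ are at most a constant $m=m(G)$.

The group $\operatorname{Gal}(E/F)$ embeds in the semidirect product of $A^*$ by a subgroup of $T/A_j$. Since $T$ is nilpotent, this subgroup acts trivially on the successive quotients of a filtration of $A$, and hence of $A^*$. So $\operatorname{Gal}(E/F)$ is nilpotent. Lemma \ref{lem:density} gives a subfield $B\in\mathcal B_F$ of $E$ with
\begin{equation}\label{eq:Lbound}
(z_j-1)^{b_j}L(z_j,V_x)\ll(R_\pi N\mathfrak r)^\epsilon D_B^{c\eta}(1+|z_j|)^{c+b_j}.
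\end{equation}

Let $\mathfrak r_B$ be the product of the primes $v\nmid g$ that ramify in $B$ but not in $\pi$. Then $\mathfrak r_B\mid\mathfrak r$ and $D_B\ll(R_\pi N\mathfrak r_B)^m$. Thus, for $3\epsilon<\kappa$,
\[
\sum_{\mathfrak r:\ \mathfrak r_B\mid\mathfrak r}N\mathfrak r^{-1-\kappa+3\epsilon}\ll N\mathfrak r_B^{-1}\leq N\mathfrak r_B^{-1/(4\nu)}\ll R_\pi^{1/(4\nu)}D_B^{-1/(4\nu m)}.
\]
Combining this with \eqref{eq:term} and \eqref{eq:Lbound}, we find that the series for $(z_j-1)^{b_j}Z$ is dominated term by term on $\Omega_j$ by a series whose sum is
\[
\ll(1+|z_j|)^{c+b_j}\sum_\pi R_\pi^{-1-1/(4\nu)+3\epsilon}\sum_{B\in\mathcal B_F}D_B^{c\eta-1/(4\nu m)}.
\]
Choose $\eta$ so that $2c\eta<1/(4\nu m)$. By Lemma \ref{lem:density}(1), the inner sum is then bounded independently of $\pi$. The outer sum converges by \eqref{eq:pisum} when $\epsilon$ is small. This proves the claim.

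\emph{Step 4: the tube theorem.} The sets $\Omega_j$ overlap only in the region of absolute convergence. So for a large integer $c'$, the function
\[
\Phi(\mathbf z)=Z(\mathbf z)\prod_{j=1}^k(z_j-1)^{b_j}(z_j+1)^{-c'}
\]
is holomorphic and bounded on the connected tube $\bigcup_j\Omega_j$. By Bochner's theorem \cite[Theorem 2.5.10]{Hormander}, a holomorphic function on a connected open tube extends to its convex hull. The extension of $\Phi$ takes no new value $\alpha$, as one sees by extending $1/(\Phi-\alpha)$, so it is still bounded.

Since $(-\eta+(k-1)\kappa)/k<-\kappa$, the convex hull contains every point $(z,\dots,z)$ with $1-\kappa\leq\Re z<2$. Now sum over $H$. The Dirichlet series
\[
\Xi(s)=\sum_{\rho\text{ surjective}}(\operatorname{disc}\rho)^{-s}
\]
continues to $\Re s\geq(1-\kappa)/\nu$ with polynomial growth in $\Im s$. Its only possible pole there is at $s=a(G)$, of order $b\leq b^*(K,G)$. Its coefficients are nonnegative. Provided that $b\geq1$, the Tauberian theorem \cite[Appendix A]{CLT} therefore gives the formula in (2), with $\deg P=b-1$.

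\emph{Step 5: the order of the pole.} Here we follow \cite{AO}. Take $A=T$ if $T$ is abelian, and $A=A_1$ otherwise. Let $\rho_0$ be a surjection attaining $b^*(K,G)$, and let $b_0\geq1$ be the number of orbits on $\mathcal C=(A\cap\MM)(-1)$. If $T$ is abelian, then $b_0=b^*(K,G)$. So it suffices to prove $b\geq b_0$.

Let $S$ contain the places dividing $g\infty$, the places ramified in $\rho_0$, and enough others that the elements $\rho_0(\Fr_v)$ with $v\in S$ meet every conjugacy class of $G$. For $v\in S$ let $W_v$ be the indicator function of the zero class. For $v\notin S$ take $f_v=0$, and let $w_v$ be $1$ at $0$, $q_v^{-\nu s}$ on $\mathcal C$, and $0$ elsewhere.

If $f$ has nonzero weight, then the image of $f\rho_0$ meets every conjugacy class and so equals $G$. The weight of $f$ is then $(\operatorname{disc}(f\rho_0)/\operatorname{disc}\rho_0)^{-s}$. By Lemma \ref{lem:poisson}, as $s$ decreases to $a(G)$ through real values,
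\[
\Xi(s)\gg\sum_x\prod_{v\notin S}\big(1+\tr V_x(\Fr_v)q_v^{-\nu s}\big).
\]
The terms with $V_x\cong V_0$ are all equal and have a pole of order exactly $b_0$. The other terms have poles of smaller order. Hence $b\geq b_0$.
\end{proof}

\begin{rem}\label{rem:nilpotent}
Vojta's inequality entered only through Corollary \ref{cor:mult}. We applied that corollary to quotients of $G$, and to modules that are subquotients of $T$ or their duals. Suppose that $G$ is nilpotent. Restricting to $K(\mu_g)$, which loses a bounded factor, turns each of these counts into a count of homomorphisms to a nilpotent group of bounded order. For a nilpotent group, induction along a central series and class field theory give the bound $O(1)^{|S|}\ll R_S^\epsilon$ (compare \cite{KW}). So for nilpotent $G$, Theorem \ref{thm:main} is independent of Theorem \ref{thm:vojta}. In this case a $G$-extension always exists, by Shafarevich's theorem.
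\end{rem}

\section{A Prototypical Example: $D_4\wr PSL_2(\mathbb F_7)$ in $S_{56}$}\label{sec:example}

Let $G_0$ be transitive of degree $d\geq2$, and let $B$ be any transitive group. An element of $G_0\wr B$ that moves a block has index at least $d$. The elements of minimal index in $G_0\wr B$ are therefore those of the individual copies of $G_0$. So each of the three conditions on $\MM$ and $T$ in Theorem \ref{thm:main} passes from $G_0$ to $G_0\wr B$.

For example, let $G_0$ be the dihedral group $D_4$ of order $8$ acting regularly, let $B=PSL_2(\mathbb F_7)\leq S_7$, and put $G=G_0\wr B$.

\begin{cor}
For every number field $K$ there are $\delta>0$ and a nonzero polynomial $P$ of degree at most $2$ such that $N_{K,56}(X;G)=X^{1/4}P(\log X)+O(X^{1/4-\delta})$.
\end{cor}

Here $G$ is not solvable and $T=D_4^7$ is not abelian. The exponent in Dummit's bound is at least $109/56$.

\begin{proof}
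The group $G$ occurs over $K$, because both $G_0$ and $B$ have regular realizations over $\Q(t)$. The five involutions of $D_4$ have index $4$, and its elements of order $4$ have index $6$. The involutions form three conjugacy classes, and each commutes with its conjugates. So $a(G)=1/4$ and $b^*(K,G)=3$, and Theorem \ref{thm:main}(2) applies.
\end{proof}

\section{Closing Remarks}

One would like an asymptotic formula for every $G$. Theorem \ref{thm:main} falls short of this in three ways.
\begin{enumerate}
\item If $T$ is not abelian, we bound the degree of $P$ by the expected value but do not prove equality.
\item If $T$ is nilpotent but some class in $\MM$ generates a nonabelian group, then Poisson summation is not available for that class. We obtain only an upper bound, in which the power of $\log X$ may be too large.
\item If $T$ is not nilpotent, as for $G=S_n$ with $n\geq3$, we obtain only the bound $X^{a(G)+\epsilon}$ of Corollary \ref{cor:mult}.
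\end{enumerate}

\appendix
\section{Tabulation of Results}

The table compares Theorem \ref{thm:main}(2) with some entries in the tables of \cite{Dummit}, for $K=\Q$. It is meant as an illustration: for groups this small the leading terms were largely known.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
\# & Isom.\ to & Exponent in \cite{Dummit} & $a(G)$ & $\deg P$\\\hline
6T4 & $A_4$ & $2$ & $1/2$ & $0$\\\hline
6T5 & $C_3\wr C_2$ & $7/4$ & $1/2$ & $1$\\\hline
6T8 & $S_4$ & $8/3$ & $1/2$ & $0$\\\hline
8T4 & $D_4$ & $17/8$ & $1/4$ & $\leq2$\\\hline
8T5 & $Q_8$ & $19/8$ & $1/4$ & $0$\\\hline
8T44 & $C_2\wr S_4$ & $27/8$ & $1$ & $0$\\\hline
\end{tabular}
\end{center}

\end{document}
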